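\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Ancient solutions of the critical heat equation]{Classification of positive ancient solutions of the critical heat equation in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all bounded positive solutions of $u_t=\Delta u+u^5$ in $\R^3\times(-\infty,0]$. Up to translations and scaling there are four: the spatially constant solution, the standard bubble, and the two orbits that leave the bubble along its unstable direction. No symmetry, decay or energy bound is assumed, and boundedness can be relaxed to polynomial growth in time. The proof uses a parabolic form of the principle that, in dimension 3, a bubble can be in equilibrium only where the regular part of the solution vanishes.
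\end{abstract}
\maketitle

\section{Introduction}

Let $p>1$. We study \emph{ancient solutions} of the semilinear heat equation, that is, classical solutions of
\begin{equation}\label{fujita}
u_t=\Delta u+u^p,\qquad u>0\qquad\hbox{in }\R^n\times(-\infty,0].
\end{equation}
A solution defined for all $t\in\R$ is called \emph{entire}. Bounded ancient solutions are the limits obtained by rescaling arbitrary positive solutions near points where they are large. A list of them is therefore a list of all local models of the equation.

For $p<\frac{n+2}{n-2}$ the list is known. There are no positive steady states \cite{GS}. After partial results in \cite{BV,PQS}, Quittner \cite{Q} proved that there are no positive entire solutions either. Combined with the Liouville theorem of Merle and Zaag \cite{MZ}, this shows that every ancient solution is independent of $x$.

\medskip
At the critical exponent $p=\frac{n+2}{n-2}$ there are positive steady states. By the theorem of Caffarelli, Gidas and Spruck \cite{CGS}, they are the translations and dilations of the \emph{standard bubble}. Fila and Yanagida \cite{FY} found entire solutions that connect a bubble to zero. For a range of supercritical exponents they also found orbits homoclinic to zero; see \cite{PQ} for radial solutions with large $p$. For $n\ge7$, Collot, Merle and Rapha\"el \cite{CMR1} proved that the ancient solutions which stay close to the bubbles in the energy norm are the bubbles themselves and two special orbits. In the same dimensions there are unbounded ancient towers of bubbles \cite{SWZ}. Bubbling forward in time has been analyzed for $n\ge7$ in \cite{WW,KM}, and for radial solutions in low dimensions in \cite{K}. We know of no classification of the bounded solutions of \eqref{fujita} at the critical exponent, in any dimension.

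\medskip
We obtain this classification for $n=3$. From now on the equation is
\begin{equation}\label{eq}
u_t=\Delta u+u^5,\qquad u>0,\qquad x\in\R^3,
\end{equation}
and we write
$$
U(y)=\frac{3^{1/4}}{(1+|y|^2)^{1/2}},\qquad
U_{\mu,\xi}(x)=\mu^{-1/2}U\Big(\frac{x-\xi}{\mu}\Big),\qquad \kappa=4^{-1/4}.
$$
Two radial solutions $V^\pm$ tend to $U$ as $t\to-\infty$ (see \S2). The solution $V^+$ increases and blows up in finite time. The solution $V^-$ is entire and decreases to zero.

\begin{teo}\label{teo1}
Every bounded solution of \eqref{eq} in $\R^3\times(-\infty,0]$ is one of
\begin{equation}\label{list}
\kappa\,(T-t)^{-1/4},\qquad U_{\mu,\xi}(x),\qquad
\mu^{-1/2}V^{\pm}\Big(\frac{x-\xi}{\mu},\frac{t-t_0}{\mu^2}\Big),
\end{equation}
with $T>0$, $\mu>0$, $\xi\in\R^3$, $t_0\in\R$. In particular, the only bounded entire solutions are $U$ and $V^-$, up to translations and scaling.
\end{teo}

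Thus bounded ancient solutions are radial about some point and monotone in time, and there is no homoclinic orbit for $n=3$, $p=5$.

\medskip
The mechanism comes from the elliptic theory. For the Neumann problem $\Delta u-\lambda u+u^5=0$ in a domain of $\R^3$, del Pino, Musso, Rom\'an and Wei \cite{DMRW} expand the energy of a bubble as $a_0+a_1\mu g_\lambda(\xi)-a_2\lambda\mu^2+\cdots$, where $g_\lambda$ is Robin's function. So a very concentrated bubble is in equilibrium only where the regular part of Green's function almost vanishes. Ageno and del Pino \cite{AD} used the same condition to construct solutions of \eqref{eq} in bounded domains that blow up in infinite time.

We turn this condition into an a priori estimate. Along any bubble of a positive solution that dissipates little energy, the regular part of the solution is small in a time-averaged sense (Proposition \ref{balance}). Every other bubble adds a positive amount to that regular part. This first bounds the number of bubbles and then shows that there is only one.

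Several tools are borrowed. We use the monotonicity formula of Giga and Kohn \cite{GK1,GK2} and the doubling argument of \cite{PQS}. Testing with negative powers of a positive solution goes back to Moser \cite{Mo}. The idea of improving an energy bound by selecting times of small dissipation is Quittner's \cite{Q}. The last step, near a single bubble, follows the strategy of \cite{CMR1}.

\medskip
Theorem \ref{teo1} is a special case of Theorem \ref{teo2}, which is stated in \S2. Dimensions $n\ge4$ are not treated here.

\section{Properties of $V^\pm$ and statement of the main result}

\begin{teo}\label{teo2}
Let $u$ solve \eqref{eq} in $\R^3\times(-\infty,0]$, and assume that for some $A>0$
\begin{equation}\label{growth}
\|u(\cdot,t)\|_\infty\le A(1+|t|)^A\qquad\hbox{for all }t\le0 .
\end{equation}
Then $u$ is one of the functions \eqref{list}.
\end{teo}

We shall use three known facts. Let $\dot H^1=\{\phi\in L^6(\R^3):\nabla\phi\in L^2\}$.

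\begin{itemize}
\item[(F1)] The positive solutions of $\Delta V+V^5=0$ in $\R^3$ are the $U_{\mu,\xi}$ \cite{CGS}.
\item[(F2)] A positive solution of $\Delta V+V^5=0$ in $B_{3R}\subset\R^3$ satisfies $\max_{\bar B_R}V\cdot\min_{\bar B_{2R}}V\le C/R$. This is Schoen's Harnack inequality; see \cite{LZ}.
\item[(F3)] The kernel of $\LL=\Delta+5U^4$ in $\dot H^1$ is spanned by $Z_0=\frac12U+y\cdot\nabla U$ and $Z_i=\partial_iU$, $i=1,2,3$. In $L^2$, the spectrum of $\LL$ in $(0,\infty)$ is one simple eigenvalue $\gamma$. Its normalized eigenfunction $Y$ is positive and decays exponentially. See \cite{R,BE}.
\end{itemize}

We write $\mathcal N(\phi)=(U+\phi)^5-U^5-5U^4\phi$, so that $|\mathcal N(\phi)|\le C(U^3\phi^2+|\phi|^5)$. The next lemma is the usual construction of a strong unstable manifold; compare \cite{FY,CMR1}.

\begin{lemma}\label{unstable}
For each $k\in\R$ there is a unique solution $V_k$ of \eqref{eq}, defined for very negative $t$, with
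\begin{equation}\label{Vk}
\|V_k-U\|_\infty=O(e^{\gamma t}),\qquad \|V_k-U-ke^{\gamma t}Y\|_2=O(e^{2\gamma t})\qquad\hbox{as }t\to-\infty .
\end{equation}
The solutions $V^\pm:=V_{\pm1}$ have the properties stated in \S1. We have $V_0=U$, and every other $V_k$ is a time translate of $V^+$ or $V^-$.

If $u$ is a bounded solution for very negative $t$ and $\|u-U\|_6=O(e^{\gamma t})$, then $u=V_k$ for some $k$.
\end{lemma}

\begin{proof}
The space $H^2(\R^3)$ is an algebra, and $\|e^{t\LL}\|_{H^2\to H^2}\le Ce^{\gamma t}$. Hence
$$\psi\mapsto\int_{-\infty}^te^{(t-s)\LL}\mathcal N(ke^{\gamma s}Y+\psi(s))\,ds$$
is a contraction of the unit ball for the norm $\sup_{t\le t_0}e^{-3\gamma t/2}\|\psi\|_{H^2}$, if $t_0$ is very negative. Its fixed point is $O(e^{2\gamma t})$ in $H^2$. Put $V_k=U+ke^{\gamma t}Y+\psi$. The negative part $v$ of $V_k$ satisfies $v_t\le\Delta v+v^5$ and $\|v\|_\infty=O(e^{\gamma t})$. So $v=0$ and $V_k>0$.

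The difference $d$ of two solutions that are $O(e^{\gamma t})$-close to $U$ in $L^2\cap L^\infty$ solves $d_t=\LL d+O(e^{\gamma t})d$. Its negative part therefore obeys $\|d_-(t)\|_2\le Ce^{\gamma(t-s)}\|d_-(s)\|_2$ for $s<t\le t_0$. If $\|d_-\|_2=O(e^{2\gamma t})$, it follows that $d\ge0$. This gives uniqueness, and with it radial symmetry and the statement on time translates. Applied to $d=\pm(V^\pm(t+h)-V^\pm(t))$, $h>0$, it gives monotonicity in time.

Thus $V^-$ is entire and decreases to a steady state below $U$. That steady state is zero by (F1), since all bubbles have the same $L^6$ norm. By Jensen's inequality $a=\int(V^+-U)Y>0$ satisfies $a'\ge ca^5$, so $V^+$ blows up.

Finally let $\phi=u-U$ be as in the last statement. Since $|\phi_t-\Delta\phi|\le C|\phi|$, we have $\|\phi\|_\infty=O(e^{\gamma t})$. Hence $\|\mathcal N(\phi)\|_2=O(e^{2\gamma t})$. The formula $\phi(t)=\int_{-\infty}^te^{(t-s)\Delta}(5U^4\phi+\mathcal N(\phi))\,ds$ gives $\|\phi\|_2=O(e^{\gamma t})$. Projecting $\phi_t=\LL\phi+\mathcal N(\phi)$ onto $Y$ and onto $Y^\perp$, where $\LL\le0$, we get \eqref{Vk} for some $k$.
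\end{proof}

Let $Q_r(x,t)=\bar B_r(x)\times[t-r^2,t]$ and $Q_r=Q_r(0,0)$. A solution in such a cylinder is understood to be positive and smooth up to its boundary. We need the following form of the doubling lemma of \cite{PQS}.

\begin{lemma}\label{doubling}
Let $L>0$ and let $u$ be a solution in $Q_{2Lr_0}(x_0,t_0)$, where $r_0=u(x_0,t_0)^{-2}$. There is a point $(x,t)$ such that $r=u(x,t)^{-2}\le r_0$, $Q_{Lr}(x,t)\subset Q_{2Lr_0}(x_0,t_0)$, and $u\le\sqrt2\,u(x,t)$ in $Q_{Lr}(x,t)$.
\end{lemma}

\begin{proof}
If $(x_0,t_0)$ fails, there is $(x_1,t_1)\in Q_{Lr_0}(x_0,t_0)$ with $r_1<r_0/2$. Then $Q_{2Lr_1}(x_1,t_1)\subset Q_{2Lr_0}(x_0,t_0)$, and we repeat. The process stops because $u$ is bounded.
\end{proof}

\begin{corollary}
Theorem \ref{teo1} holds. Moreover, let $u_j$ be solutions in $Q_1$ with $u_j(0,0)\to\infty$. Then there are $(x_j,t_j)\to(0,0)$ and $r_j\to0$ such that a subsequence of $r_j^{1/2}u_j(x_j+r_jx,t_j+r_j^2t)$ converges locally uniformly to one of the functions \eqref{list}.
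\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{teo2} and Lemma \ref{unstable}. For the second, apply Lemma \ref{doubling} with $L=u_j(0,0)$. The limit is a bounded ancient solution.
\end{proof}

We now turn to the proof of Theorem \ref{teo2}. Section \ref{sec3} collects the energy identities. In Section \ref{sec4} we define the bubbles of a solution and study the linearized problem near one of them. Section \ref{sec5} contains the estimate for the regular part, and Section \ref{sec6} derives a Harnack inequality from it. In Section \ref{sec7} we show that the energy at $t=-\infty$ is finite and identify the two cases that can occur. Both are settled in Section \ref{sec8}.

\section{Energy identities}\label{sec3}

For a space-time set $S$ we call $\DD(S)=\iint_Su_t^2$ the \emph{dissipation} in $S$. It is invariant under the scaling $u^\lambda(x,t)=\lambda^{1/2}u(\lambda x,\lambda^2t)$.

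Let $u$ be as in Theorem \ref{teo2}. By parabolic estimates its derivatives also grow at most polynomially in $|t|$, uniformly in $x$. Given a \emph{center} $(a,T)\in\R^3\times\R$, set
$$\tau=T-t,\qquad s=-\log\tau,\qquad w(y,s)=\tau^{1/4}u(a+\sqrt\tau\,y,t).$$
Then
$$
w_s=\Delta w-\tfrac12y\cdot\nabla w-\tfrac14w+w^5,\qquad
u_t^2\,dx\,dt=\big(w_s+\tfrac12y\cdot\nabla w+\tfrac14w\big)^2dy\,ds .
$$
Write $\av f=(4\pi)^{-3/2}\int fe^{-|y|^2/4}dy$. The Giga--Kohn energy is
\begin{equation}\label{E}
E=\av{\tfrac12|\nabla w|^2+\tfrac18w^2-\tfrac16w^6}
=(4\pi)^{-3/2}\int\Big(\frac{|\nabla u|^2}2+\frac{u^2}{8\tau}-\frac{u^6}6\Big)e^{-\frac{|x-a|^2}{4\tau}}dx .
\end{equation}
The following lemma is essentially contained in \cite{GK1,GK2}.

\begin{lemma}
For every center,
\begin{gather}
\frac{dE}{ds}=-\av{w_s^2},\qquad \av{w^6}=3E+\tfrac32\av{ww_s},\label{GK}\\
\av{|y|^2|\nabla w|^2}\le C\big(\av{w_s^2}+\av{w_s^2}^{1/2}\av{w^2}^{1/2}\big),\label{poh}\\
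\av{|y|^2|\nabla w|^2+|y|^2w^6+|y|^4w^2}\le C\big(\av{w_s^2}+\av{w^2}\big).\label{tails}
\end{gather}
If $u$ exists for all $t<T$, then also
\begin{equation}\label{kaplan}
\av w\le\kappa,\qquad \av{w^2}^3\le3E .
\end{equation}
\end{lemma}

\begin{proof}
Testing the equation against $w_s$ and $w$ gives \eqref{GK}. By Jensen's inequality,
$$\av w'\ge\av w^5-\tfrac14\av w,\qquad \tfrac34\av{w^2}'\ge\av{w^2}^3-3E.$$
Since $E$ is nonincreasing, a failure of \eqref{kaplan} would force blow-up at a finite $s$.

Testing against $|y|^2w$ and $y\cdot\nabla w$, and combining with the test against $w$, we find
\begin{gather*}
\av{|y|^2ww_s}=\av{|y|^2w^6-|y|^2|\nabla w|^2+3w^2-\tfrac34|y|^2w^2},\\
\av{w_s\,(y\cdot\nabla w+\tfrac12w-\tfrac1{12}|y|^2w)}=-\tfrac16\av{|y|^2|\nabla w|^2}.
\end{gather*}
Expanding $\av{|\nabla f-\frac14yf|^2}\ge0$ gives
\begin{equation}\label{gauss}
\av{|y|^2f^2}\le16\av{|\nabla f|^2}+12\av{f^2}.
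\end{equation}
With $f=|y|w$ this yields $\av{|y|^4w^2}\le C\av{|y|^2|\nabla w|^2+w^2}$. Now \eqref{poh} and \eqref{tails} follow from the two identities and the Cauchy--Schwarz inequality.
\end{proof}

For centers with $T\le0$ we note one consequence. If $E\le E_0$ on an interval of length at most one, then \eqref{GK} and \eqref{kaplan} bound the integral of $\av{|\nabla w|^2+w^2+w^6}$ over that interval in terms of $E_0$.

\section{Single bubbles and the linear problem}\label{sec4}

Fix $\chi\in C_c^\infty(B_1)$ with $\chi\ge0$, $\chi\not\equiv0$, and let $\delta>0$ be small. We call $(\mu,\xi)$ a \emph{$\delta$-bubble} of a function $v$ if $\tilde v(y)=\mu^{1/2}v(\xi+\mu y)$ satisfies
\begin{equation}\label{bubble}
|\tilde v/U-1|\le\delta\quad\hbox{in }B_{1/\delta},\qquad \int(\tilde v-U)\chi Z_i=0,\quad i=0,\dots,3 .
\end{equation}
The matrix $(\int\chi Z_iZ_j)$ is invertible. So the implicit function theorem applies whenever $\|v-U\|_{L^\infty(B_2)}$ is small. It gives exactly one pair $(\mu,\xi)$ in a fixed neighborhood of $(1,0)$ that satisfies the orthogonality conditions, and this pair depends smoothly on $v$.

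A \emph{branch} of a solution $u$ is a $C^1$ curve $(\mu(t),\xi(t))$ of $\delta$-bubbles of $u(\cdot,t)$. Differentiating the orthogonality conditions, we get
\begin{equation}\label{speed}
|\mu'|+|\xi'|\le CD(t),\qquad D(t):=\|u_t(\cdot,t)\|_{L^2(B_{\mu/\delta}(\xi))},
\end{equation}
with $C$ independent of $\delta$.

\begin{lemma}\label{basic}
For every sufficiently small $\delta$ the following holds.

$(a)$ Distinct $\delta$-bubbles of a function satisfy $|\xi_1-\xi_2|\ge\max(\mu_1,\mu_2)/(2\delta)$.

$(b)$ There is $L>4/\delta$ such that every positive solution of $\Delta V+V^5=0$ in $B_L$ with the $\delta$-bubble $(1,0)$ satisfies $|V/U-1|\le\delta/4$ in $B_{2/\delta}$.

$(c)$ There are $L_1,\ve_1>0$ with the following property. Let $u$ be a solution in $Q_{2L_1r}(x,t)$, $r=u(x,t)^{-2}$, with dissipation at most $\ve_1$. Then at some time $t_1\in[t-4L_1^2r^2,t]$ it has a $\delta$-bubble with $\mu\le4r$ and $|\xi-x|\le(2L_1+4)r$.
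\end{lemma}

\begin{proof}
$(a)$ Let $(\mu_2,\xi_2)=(1,0)$, $\mu_1\ge1$ and $|\xi_1|<\mu_1/(2\delta)$. By \eqref{bubble}, the polynomials $(\mu_1^2+|y-\xi_1|^2)/\mu_1$ and $1+|y|^2$ differ by $O(\delta)$ on $B_1$. Hence $(\mu_1,\xi_1)=(1,0)+O(\delta)$, and the two pairs coincide by uniqueness.

$(b)$ Let $V_j$ be counterexamples with $L=j$. By superharmonicity, $V_j\ge c(|y|^{-1}-j^{-1})$ for $|y|\ge1$. So (F2) bounds $V_j$ uniformly in $B_{j/4}$. By (F1), a subsequence converges to some $U_{\mu,\xi}$ having the $\delta$-bubble $(1,0)$. The comparison of polynomials in $(a)$ gives $(\mu,\xi)=(1,0)$, a contradiction.

$(c)$ Take counterexamples with $L_1\to\infty$ and $\ve_1\to0$, and rescale at the points given by Lemma \ref{doubling}. The limit is a steady state with value $1$ at the origin. It is therefore $U_{\mu,\xi}$ with $\mu^2+|\xi|^2=\sqrt3\mu$, and so $\mu,|\xi|\le\sqrt3$. The implicit function theorem now produces the required bubble.
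\end{proof}

We shall use the Hardy inequality
\begin{equation}\label{hardy}
\int\frac{f^2\eta}{(1+|y|^2)^2}\le C\int\frac{|\nabla f|^2\eta}{1+|y|^2}+C\int_{B_2}f^2 ,
\end{equation}
where $0\le\eta\le1$ is any radial nonincreasing cutoff. To prove it, let $F=y(1+|y|^2)^{-2}$ and integrate $f^2\eta\Div F$ by parts. We have $F\cdot\nabla\eta\le0$, and $-\Div F\ge\frac15(1+|y|^2)^{-2}$ for $|y|\ge2$. The Cauchy--Schwarz inequality then gives \eqref{hardy}.

\begin{lemma}\label{core}
For each $\sigma>0$ there is $C_\sigma$ such that the following holds for all sufficiently small $\delta$. If $(1,0)$ is a $\delta$-bubble of a smooth function $v$ and $g=(U/v)^2$, then
$$
\|g-1\|_{H^1(B_2)}^2\le\sigma\int_{B_{1/\delta}}\frac{|\nabla g|^2}{1+|y|^2}+C_\sigma\int_{B_{1/\delta}}(\Delta v+v^5)^2 .
$$
\end{lemma}

\begin{proof}
It suffices to find one admissible $\delta$. Otherwise there are counterexamples $v_j$ with $\delta=1/j$ and $C_\sigma=j$. Put $a_j=\|v_j/U-1\|_{H^1(B_2)}$ and $\phi_j=(v_j-U)/a_j$. Then $\int_{B_j}U^2|\nabla(\phi_j/U)|^2\le C/\sigma$, and $\Delta\phi_j+(5+o(1))U^4\phi_j\to0$ in $L^2_{loc}$.

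So $\phi_j$ is bounded in $H^2_{loc}$, and a subsequence converges in $H^1_{loc}$ to some $\phi\ne0$. The limit satisfies $\LL\phi=0$, $\int\phi\chi Z_i=0$ and $\int U^2|\nabla(\phi/U)|^2<\infty$. By \eqref{hardy} we have $\phi/(1+|y|)\in L^2$, and hence $\phi\in\dot H^1$. Then (F3) gives $\phi=0$, a contradiction.
\end{proof}

\section{The regular part at a bubble}\label{sec5}

In this section $u$ is a solution in $Q_1$ with
\begin{equation}\label{setting}
u\ge b\quad\hbox{for some }b\in(0,1],\qquad \DD(Q_1)\le1 .
\end{equation}
We consider a branch defined on $[-\frac12,0]$ with $|\xi|\le\frac12$ and $\mu\le\delta/8$. Fix a smooth nonincreasing $\zeta$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. Set
$$
\omega=\mu^2+|x-\xi|^2,\qquad \eta=\zeta(|x-\xi|)^2,\qquad g=\Big(\frac{U_{\mu,\xi}}u\Big)^2=\frac{\sqrt3\,\mu}{\omega u^2},
$$
and define
$$
X(t)=\mu^{-2}\int(g-1)^2\omega^{-2}\eta\,dx .
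$$
This quantity measures the regular part of $u$ at the bubble. If $u=U_{\mu,\xi}+\beta$ with a constant $\mu^{1/2}\ll\beta\ll\mu^{-1/2}$, then $X$ is comparable to $\beta\mu^{-5/2}$.

\begin{prop}\label{balance}
If $\delta$ is sufficiently small, there is $C_1=C_1(\delta)$ such that
$$
\mu\ge b^4/C_1\quad\hbox{on }[-\tfrac14,0],\qquad
\int_{-1/4}^0\big(b^4X+b^5\mu^{-5/2}\big)\,dt\le C_1 .
$$
\end{prop}

\begin{proof}
Let $z=1-2\mu^2/\omega$, so that $\mu\partial_\mu U_{\mu,\xi}=\frac12zU_{\mu,\xi}$. Put $\tilde g(y)=g(\xi+\mu y)$ and
\begin{gather*}
G=\mu^{-2}\int|\nabla g|^2\omega^{-1}\eta,\qquad M=\mu^{-2}\int g^2\omega^{-1}\eta,\qquad H=\mu^{-3}\|\tilde g-1\|^2_{H^1(B_2)},\\
J=\mu^{-2}\int g^2\omega^{-1}z\eta-\frac{6\pi^2}\mu=3\int u^{-4}\omega^{-3}z\eta-\frac{6\pi^2}{\mu}.
\end{gather*}
Until $\sigma$ is chosen below, constants do not depend on $\delta$.

\smallskip\noindent\emph{Step 1: comparisons.}
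By \eqref{bubble}, $M\ge c/(\delta\mu)$. Since $|z|\le1$, and $z\ge\frac35$ outside $B_{2\mu}(\xi)$, we have $J\ge\frac35M-C/\mu$. Together with \eqref{hardy} and Lemma \ref{core}, this gives, for small $\delta$,
\begin{equation}\label{compare}
\tfrac12M\le J\le M,\qquad X\le C(G+H),\qquad H\le\sigma G+C_\sigma D^2M .
\end{equation}
On the support of $\nabla\eta$ we have
\begin{equation}\label{cut}
\mu^{-2}g^2\le Cb^{-4},\qquad \mu^{-2}|\nabla z|\le C.
\end{equation}

\smallskip\noindent\emph{Step 2: the derivative of $J$.}
Write $J'=T_1+T_2+T_3$, where the three terms come from $u_t$, $\mu'$ and $\xi'$. With $h=u/U_{\mu,\xi}=g^{-1/2}$, equation \eqref{eq} reads
$$u_t/u=\omega h^{-1}\Div(\omega^{-1}\nabla h)+U_{\mu,\xi}^4(h^4-1).$$
Hence
$$
-4\,\frac{u_t}u\,g^2\omega^{-1}=\Div(\omega^{-1}\nabla g^2)+4U_{\mu,\xi}^4\,\omega^{-1}(g^2-1)-5\omega^{-1}|\nabla g|^2 .
$$
The dilation mode satisfies $\Div(\omega^{-1}\nabla z)+4U_{\mu,\xi}^4\omega^{-1}z=0$. So when we test against $z\eta$, the first two terms leave only a contribution from $\nabla\eta$:
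$$
T_1=-5\mu^{-2}\int|\nabla g|^2\omega^{-1}z\eta+\mu^{-2}\int\omega^{-1}\big((g^2-1)\nabla z-2zg\nabla g\big)\cdot\nabla\eta .
$$
The first term is at most $-3G+8H$. By \eqref{cut} and Young's inequality,
$$T_1\le-2G+8H+Cb^{-4}.$$

Next, $\omega^2\partial_\mu(\omega^{-3}z)=\mu(16\mu^2\omega^{-3}-10\omega^{-2})$, and the integral of the last bracket over $\R^3$ is $-6\pi^2/\mu$. Therefore
$$
T_2=\frac{\mu'}\mu\int_{\R^3}(g^2\eta-1)(16\mu^2\omega^{-3}-10\omega^{-2}).
$$
Write $g^2\eta-1=(g-1)(g+1)\eta-(1-\eta)$ and note that $\int(g+1)^2\omega^{-2}\eta\le2M+2\pi^2/\mu\le CM$. By \eqref{speed},
$$|T_2|\le CD\,(X^{1/2}M^{1/2}+\mu^{-1}).$$

Finally, $\omega^2\nabla(\omega^{-3}z)=\nabla\Psi$, where $\Psi=3\omega^{-1}-4\mu^2\omega^{-2}$ satisfies $|\Psi|\le3\omega^{-1}$. Thus
$$
T_3=-\mu^{-2}\xi'\cdot\int g^2\omega^2\nabla(\omega^{-3}z\eta)
=\mu^{-2}\xi'\cdot\int\big(2\Psi\eta\,g\nabla g+g^2(\Psi-\omega^{-1}z)\nabla\eta\big),
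$$
and so $|T_3|\le CDM^{1/2}(G^{1/2}+b^{-2})$.

Adding the three bounds and using $X\le C(G+H)$, we obtain
$$J'\le-G+CH+C(1+D^2)M+Cb^{-4}.$$
We now choose $\sigma$ with $C\sigma\le\frac12$, and then $\delta$. By \eqref{compare},
\begin{equation}\label{main}
J'\le-cX+C(1+D^2)J+Cb^{-4}.
\end{equation}

\smallskip\noindent\emph{Step 3: the lower bound on $u$.}
Let $\ell=\mu^{1/2}/b$, so that $\ell\ge\mu$ and $g\le\sqrt3\,\ell^2/\omega$. If $\ell\le\frac1{24}$, then $g\le\frac12$ and $\eta=1$ for $2\ell\le|x-\xi|\le3\ell$, and so $b^4X\ge c\ell^{-5}$. In all cases,
\begin{equation}\label{ell}
b^5\mu^{-5/2}=\ell^{-5}\le C(1+b^4X).
\end{equation}
Split the integral $M$ at $\omega=r^2$. Use $g^2\le2(g-1)^2+2$ where $\omega\le r^2$, and $g^2\le3\ell^4\omega^{-2}$ elsewhere. This gives
$$b^4M\le2r^2b^4X+C\ell^{-4}+Cr^{-3}.$$
With $r=(1+b^4X)^{-1/5}$ and \eqref{ell}, we get $b^4J\le C(1+b^4X)^{4/5}$.

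Set $j(t)=b^4J(t)\exp(-C\int_{-1/2}^t(1+D^2))$, with $C$ as in \eqref{main}. Since $\int D^2\le1$, the exponential factor is bounded below. Hence
$$j'\le-c\,b^4X+C\le-c'j^{5/4}+C'.$$
The second inequality gives $j\le C$ on $[-\frac14,0]$, whatever the value of $j(-\frac12)$. The first then bounds $\int_{-1/4}^0b^4X$. We conclude by \eqref{ell} and $J\ge c/\mu$.
\end{proof}

From now on $\delta$ is fixed, and a \emph{bubble} means a $\delta$-bubble.

\section{A Harnack inequality}\label{sec6}

To apply Proposition \ref{balance} we must continue bubbles in time. The danger is that a much smaller bubble enters the core of the one being followed. We exclude this by induction on scales.

\begin{lemma}\label{improve}
Let $u$ be a solution in $Q_{3L}$ with the bubble $(1,0)$ at time $0$. If $\DD(Q_{3L})$ is small, then $u\ge b_0$ in $Q_{2L}$, where $b_0=b_0(L)\in(0,1]$. If moreover $u\le S$ in $Q_L$ and $\DD(Q_{3L})\le\ve(S)$, then $(1,0)$ is a $\delta/2$-bubble at time $0$.
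\end{lemma}

\begin{proof}
We have $\|u(0)-u(-9L^2)\|_{L^2(B_1)}\le3L\,\DD(Q_{3L})^{1/2}$, so $\int_{B_1}u(x,-9L^2)\,dx\ge c$. The lower bound follows from the positivity of the Dirichlet heat kernel of $B_{3L}$. If the dissipation tends to zero with $S$ fixed, a subsequence converges to a steady state in $B_L$, locally uniformly up to $t=0$. Lemma \ref{basic}$(b)$ applies to that limit.
\end{proof}

Let $\mu_*=1/(100L)$. For a solution in $Q_1$, call a bubble at a time $t\in[-\frac12,0]$ \emph{small} if $\mu\le\mu_*$ and $|\xi|\le\frac12$. Let $\TT$ be the set of branches of small bubbles defined on all of $[-\frac12,0]$.

\begin{prop}\label{harnack}
There are $\ve_0,C_0>0$ with the following property. Let $u$ be a solution in $Q_1$ with $\DD(Q_1)\le\ve_0$ and $u\ge b$, where $b\in(0,1]$. Then
\begin{equation}\label{H}
u(0,0)\le C_0b^{-2}.
\end{equation}
Moreover, every bubble at a time in $[-\frac12,0]$ with $\mu\le\mu_*/2$ and $|\xi|\le\frac13$ lies on a branch in $\TT$.
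\end{prop}

\begin{proof}
Choose $C_0$ large in terms of $C_1$, $L_1$ and $\mu_*$. Then choose $\ve_0\le\min(1,\ve_1)$ so small that Lemma \ref{improve} applies with $S=C_0b_0^{-2}$, and that $C\sqrt{\ve_0}\le\mu_*/2$ with $C$ as in \eqref{speed}.

The bound \eqref{H} is trivial when $\max u\le C_0$. Assume it is known for all solutions with maximum at most $S'$, and let $\max u\le2S'$. We prove both assertions for $u$.

Rescale a small bubble to $(1,0)$ at time $0$. The rescaled solution is defined in $Q_{3L}$, and its maximum is at most $S'$ because $\mu\le\frac14$. By Lemma \ref{improve} it is at least $b_0$ in $Q_{2L}$. The induction hypothesis, applied in unit cylinders, bounds it by $C_0b_0^{-2}$ in $Q_L$. So, by Lemma \ref{improve} again, every small bubble is a $\delta/2$-bubble. By the implicit function theorem it therefore extends to a branch for nearby times.

Along a branch, \eqref{speed} gives
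\begin{equation}\label{holder}
|\mu(t)-\mu(t')|+|\xi(t)-\xi(t')|\le C\big(\DD(Q_1)\,|t-t'|\big)^{1/2}.
\end{equation}
Thus a branch starting with $\mu\le\mu_*/2$ and $|\xi|\le\frac13$ remains small. Its scale stays away from zero because $u$ is bounded, and \eqref{bubble} is a closed condition. So the branch extends to $[-\frac12,0]$.

Suppose now that $r=u(0,0)^{-2}<b^4/C_0^2$. Lemma \ref{basic}$(c)$ gives a bubble with $\mu\le4r$ at a time in $[-\frac14,0]$, and this bubble lies on a branch in $\TT$. Proposition \ref{balance} gives $b^4/C_1\le4b^4/C_0^2$, which is false. This completes the induction.
\end{proof}

\begin{corollary}\label{structure}
Under the assumptions of Proposition \ref{harnack}, the following holds with a universal constant $C_2$.

$(a)$ If $(x,t)\in Q_{1/4}$ and $u(x,t)\ge C_2$, then some branch in $\TT$ satisfies
$$\mu(t)+|\xi(t)-x|\le C_2\,u(x,t)^{-2}.$$

$(b)$ Distinct branches in $\TT$ are distinct at every time, and $\#\TT\le C_2\iint_{Q_1}u^6$.

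$(c)$ For $\Lambda\ge C_2$,
$$
\Big|\Big\{t\in[-\tfrac1{16},0]:\ \max_{\bar B_{1/4}}u(\cdot,t)>\Lambda/b\Big\}\Big|\le C\Lambda^{-5}\iint_{Q_1}u^6 .
$$
\end{corollary}

\begin{proof}
Part $(a)$ follows from Lemma \ref{basic}$(c)$, Proposition \ref{harnack} and \eqref{holder}.

The set of times at which two branches agree is closed, and it is open by local uniqueness. By Lemma \ref{basic}$(a)$, the balls $B_\mu(\xi)$ of distinct branches are therefore disjoint at each time. Each ball carries a fixed amount of $\int u^6$. This proves $(b)$.

At a time in the set in $(c)$, part $(a)$ gives a branch with $b^5\mu^{-5/2}\ge c\Lambda^5$. By Proposition \ref{balance}, a given branch satisfies this for a set of times of measure at most $C\Lambda^{-5}$. Now use $(b)$.
\end{proof}

\begin{corollary}\label{limitU}
Let $u_j$ be solutions in $Q_{R_j}$, $R_j\to\infty$, with the bubble $(1,0)$ at time $0$ and with $\DD(Q_R)\to0$ for each $R$. Then $u_j\to U$ in $C^1_{loc}(\R^3\times(-\infty,0])$.
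\end{corollary}

\begin{proof}
As in Lemma \ref{improve}, the $u_j$ are bounded below on each $Q_R$. By \eqref{H} they are bounded above. Any limit is a steady state with the bubble $(1,0)$, and hence equals $U$.
\end{proof}

\section{The energy at $t=-\infty$}\label{sec7}

Let $u$ be as in Theorem \ref{teo2}. Unless stated otherwise the center is $(0,0)$. Put $E_\infty=\lim_{s\to-\infty}E(s)$, which is positive by \eqref{kaplan}. Define
$$
u_j=u^{4^j},\qquad N_j=E\big|_{t=-16^j/4},\qquad m_j=\int_{B_1}u_j(x,-\tfrac14)\,dx .
$$
The energy of $u_j$ lies between $N_j$ and $N_{j+1}$ for $-4\le t\le-\frac14$. By \eqref{growth} and \eqref{kaplan}, we have $N_j\le C^j$ and $m_j\le C$, and $u_j\le C^j$ for those times.

Since $\int_{B_4}u_j(x,-4)\,dx=32\,m_{j+1}$, Duhamel's formula gives, for every $R$,
\begin{equation}\label{mass}
u_j\ge c_R\,m_{j+1}\quad\hbox{in }B_R\times[-3,-\tfrac14],\qquad
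\int_{-3}^{-1}\!\!\int_{B_R}u_j^5\le C_R\,m_j .
\end{equation}
In particular $m_j\ge c\,m_{j+1}$.

\begin{prop}\label{finite}
$E_\infty<\infty$.
\end{prop}

\begin{proof}
Assume that $N_j\to\infty$.

\smallskip\noindent\emph{Step 1: a lower bound.}
Fix $\Lambda$, and let $j$ be large with $N_{j+1}\le\Lambda N_j$. Write $N=N_j$. For $u_j$ and $-4\le t\le-\frac14$ we have $\int\av{w_s^2}\,ds\le\Lambda N$ and $\av{w^2}\le CN^{1/3}$. By \eqref{GK} and \eqref{tails},
\begin{equation}\label{upN}
\int_{-3}^{-1}\!\!\int_{B_{R+1}}\big((\partial_tu_j)^2+u_j^6\big)\le C_{R,\Lambda}\,N\qquad\hbox{for every }R.
\end{equation}
On a subset of $[-2,-1]$ of measure at least $\frac34$ we have $\av{w_s^2}\le8\Lambda N$. At those times, \eqref{GK} and \eqref{tails} give
$$3N\le\int_{B_R}u_j^6+C\Lambda R^{-2}N+C_\Lambda N^{2/3}.$$
Hence, for some $R=R(\Lambda)$,
\begin{equation}\label{lowN}
\int_{B_R}u_j^6(x,t)\,dx\ge N\quad\hbox{on a subset of $[-2,-1]$ of measure at least }\tfrac34 .
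\end{equation}

\smallskip\noindent\emph{Step 2: choice of scales.}
Since $N_j\le C^j$, for some $\Lambda$ there are infinitely many indices as in Step 1. For these indices, \eqref{lowN}, \eqref{mass} and $u_j\le C^j$ give $m_j\ge C^{-j}$. So $N_j/m_j\le C^j$ infinitely often. It follows that the ratio
$$\frac{N_{j+1}}{N_j}\cdot\frac{m_j}{m_{j+1}}$$
is bounded along a subsequence. Both factors are bounded below, so along that subsequence
$$N_{j+1}\le\Lambda N_j,\qquad m_j\le\Lambda m_{j+1}$$
for a new constant $\Lambda$. Fix $R=R(\Lambda)$. From here on constants may depend on $\Lambda$ and $R$. By \eqref{mass} there is $b=b_j\in(0,1]$ such that
$$u_j\ge b\quad\hbox{in }B_{R+1}\times[-3,-1],\qquad \int_{-3}^{-1}\!\!\int_{B_R}u_j^5\le Cb.$$

\smallskip\noindent\emph{Step 3: an upper bound.}
Divide $[-2,-1]$ into intervals $[t_i-\varrho^2/16,t_i]$, where $\varrho^2$ is comparable to $c_1/N$. Discard an interval if the dissipation in $B_{R+1}\times[t_i-\varrho^2,t_i]$ exceeds $\ve_0$. By \eqref{upN}, the discarded intervals have total length at most $CN\varrho^2$. This is at most $\frac18$ if $c_1$ is small.

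For each remaining interval, cover $B_R$ by balls $B_{\varrho/4}(x_l)$ so that the cylinders $Q_\varrho(x_l,t_i)$ have bounded overlap. Apply Corollary \ref{structure}$(c)$ in each cylinder after scaling; the lower bound becomes $\varrho^{1/2}b$. Summing and using \eqref{upN}, we find that the remaining times at which $\sup_{B_R}u_j>\Lambda'/(\varrho b)$ have measure at most $C(\Lambda')^{-5}N$. This is at most $\frac18$ for $\Lambda'=C'N^{1/5}$ with $C'$ large.

Outside a further set of measure $\frac14$ we have $\int_{B_R}u_j^5\le Cb$. So on a subset of $[-2,-1]$ of measure at least $\frac12$,
$$
\int_{B_R}u_j^6\le\sup_{B_R}u_j\int_{B_R}u_j^5\le C\Lambda'/\varrho\le CN^{7/10}.
$$
This contradicts \eqref{lowN} for large $j$.
\end{proof}

The limit $E_\infty$ is the same for every center, and so
\begin{equation}\label{entropy}
E\le E_\infty\qquad\hbox{for all centers $(a,T)\in\R^3\times\R$ and all times.}
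\end{equation}
Indeed, as $t\to-\infty$ the ratio of the weights in \eqref{E} for two centers tends to $1$ uniformly in $|x|\le|t|^{2/3}$. The region $|x|>|t|^{2/3}$ contributes $o(1)$, by \eqref{growth}. It suffices to compare along times at which $\av{|\nabla w|^2+w^2+w^6}$ is bounded.

The constant $\kappa$ has energy $\frac1{24}$. A bubble concentrated at the center has energy
$$
E_U=\tfrac13(4\pi)^{-3/2}\int U^6=\frac{\sqrt{3\pi}}{32}>\frac1{24}.
$$

\begin{lemma}\label{limits}
Let $w_j$ be profiles of $u$ for centers with $T\le0$, translated in $s$. Assume that $\int_I\av{(\partial_sw_j)^2}\,ds\to0$ for every bounded interval $I$. Then $\int_I\av{|y|^2|\nabla w_j|^2}\,ds\to0$. Moreover, along a subsequence, $\av{(w_j-c)^2}\to0$ locally uniformly in $s$, where $c=0$ or $c=\kappa$.

If $c=\kappa$, then the convergence holds in $C^2_{loc}$, and the limit of the energies is at most $\frac1{24}$.
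\end{lemma}

\begin{proof}
The first claim follows from \eqref{poh}, \eqref{kaplan} and \eqref{entropy}. The integrals of $\av{|\nabla w_j|^2+w_j^6+|y|^4w_j^2}$ over $I$ are bounded. So a subsequence converges in the weighted space $L^2$, and the limit is a constant $c$. The convergence is uniform in $s$ because $\partial_sw_j\to0$. The $L^6$ bound lets us pass to the limit in the equation, so $c^5=c/4$.

Let $c=\kappa$. The corresponding rescalings of $u$ are bounded below on compact subsets of $\R^3\times(-\infty,0)$, by the heat kernel. In such a set, the dissipation in a cylinder of radius $r$ is at most $o(1)+Cr^2$. So \eqref{H} gives local upper bounds, and the convergence is smooth. It follows that $\int_I\av{|\nabla w_j|^2}\,ds\to0$. Fatou's lemma gives the bound on the energy.
\end{proof}

\begin{prop}\label{dichotomy}
As $s\to-\infty$, one of the following holds.

$(i)$ $w\to\kappa$ in $C^2_{loc}$, and $E_\infty\le\frac1{24}$.

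$(ii)$ $\av{w^2}\to0$ and $E_\infty=E_U$. Moreover, $u$ has a branch on some interval $(-\infty,t_0]$ with $\mu+|\xi|=o(\sqrt{|t|})$, and along this branch
\begin{equation}\label{toU}
\mu(t)^{1/2}u\big(\xi(t)+\mu(t)y,\,t+\mu(t)^2t'\big)\to U(y)\quad\hbox{in }C^1_{loc}(\R^3\times(-\infty,0]).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{limits} and continuity, $\av{w^2}$ tends to $\kappa^2$ or to $0$. The first case is $(i)$. Assume the second.

Consider $u^\lambda$ in $Q=Q_1(0,-1)$ as $\lambda\to\infty$. By \eqref{tails}, both $\DD(Q)$ and $\iint_Q|x|^2(u^\lambda)^6$ tend to zero. So the results of \S\ref{sec6} apply in $Q$. Since $\int_{B_\mu(\xi)}|x|^2(u^\lambda)^6\ge c(\mu^2+|\xi|^2)$ for any bubble, \eqref{holder} shows that
\begin{equation}\label{tiny}
\sup(\mu+|\xi|)\to0,\quad\hbox{uniformly over the branches in }\TT .
\end{equation}
By \eqref{GK} and \eqref{tails}, $\iint_{Q_{1/4}(0,-1)}(u^\lambda)^6\ge c>0$, whereas $u^\lambda\to0$ in $L^2(Q)$. So the maximum of $u^\lambda$ in $Q_{1/4}(0,-1)$ tends to infinity, and $\TT\ne\emptyset$ by Corollary \ref{structure}$(a)$.

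By \eqref{tiny} and Proposition \ref{harnack}, such a branch can be extended backward repeatedly, each time from $t$ to $\frac32t$. This gives the branch in $(ii)$, and \eqref{toU} follows from Corollary \ref{limitU}.

It remains to compute $E_\infty$. The lower bound on $\iint u_j^6$ and \eqref{mass} give $m_j\ge C^{-j}$. Hence $m_j\le\Lambda m_{j+1}$ along a subsequence. For these $j$ there is $b=b_j\to0$ with
$$u_j\ge b\quad\hbox{in }Q,\qquad \iint_Qu_j^5\le Cb.$$

We claim that $\TT$ has only one element for large $j$. Suppose it has two. By Proposition \ref{balance}, there is a time $t\in[-\frac{17}{16},-1]$ at which $\int_{B_1}u_j^5\le Cb$ and $b^4X_i\le C$ for $i=1,2$. Since $\mu_i^{1/2}\le C\int_{B_1}u_j^5\le Cb$, we get
\begin{equation}\label{two}
\sum_{i=1,2}\int(g_i-1)^2\omega_i^{-2}\eta_i=\sum_{i=1,2}\mu_i^2X_i\le C .
\end{equation}
Let $\mu_1\ge\mu_2$ and $d=|\xi_1-\xi_2|$. Then $d\ge\mu_1/(2\delta)$ by Lemma \ref{basic}$(a)$, and $d\to0$ by \eqref{tiny}. In $B_{d/10}(\xi_1)$ we have
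$$\frac{g_1}{g_2}=\frac{\mu_1\omega_2}{\mu_2\omega_1}\ge4,\qquad \omega_i\le2d^2,\qquad \eta_i=1.$$
So $(g_1-1)^2+(g_2-1)^2\ge c$ in that ball, and the left side of \eqref{two} is at least $c/d$. This contradiction proves the claim.

Let $(\mu,\xi)$ be the unique branch. By Proposition \ref{balance} we can choose $t\in[-\frac{17}{16},-1]$ with
$$\int_{B_1}u_j^5\le Cb,\qquad \mu^{1/2}\ge cb,\qquad \av{w_s^2}\to0.$$
By Corollary \ref{structure}$(a)$, $u_j\le C+C|x-\xi|^{-1/2}$ in $B_{1/4}$. Hence, for every $K$,
$$
\int_{B_{1/4}\setminus B_{K\mu}(\xi)}u_j^6\le C\big(1+(K\mu)^{-1/2}\big)b\le o(1)+CK^{-1/2}.
$$
The integral over $B_{K\mu}(\xi)$ tends to $\int_{B_K}U^6$, by Corollary \ref{limitU}. The contribution of $|x|\ge\frac14$ to $\av{w^6}$ tends to zero, by \eqref{tails}. So $\av{w^6}\to3E_U$, and \eqref{GK} gives $E_\infty=E_U$.
\end{proof}

\section{Final argument}\label{sec8}

\begin{prop}\label{ode}
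In case $(i)$ of Proposition \ref{dichotomy}, $u=\kappa(T-t)^{-1/4}$ for some $T>0$.
\end{prop}

Once the bound in Step 1 below is known, this is a Liouville theorem of Merle--Zaag type \cite{MZ,CMR2}. We give a direct proof for positive solutions, using the auxiliary function of Friedman and McLeod \cite{FM}.

\begin{proof}
\emph{Step 1: $|t|^{1/4}\|u(t)\|_\infty$ is bounded.}
Let $r(t)=\|u(t)\|_\infty^{-2}$, and suppose that $r(t_j)^2/|t_j|\to0$ with $t_j\to-\infty$. Choose $k_j\to\infty$ with $k_jr(t_j)^2/|t_j|\to0$. The iteration of Lemma \ref{doubling}, in the time variable alone, gives times $t_j'$ such that $r\ge\frac12r(t_j')$ for $|t-t_j'|\le k_jr(t_j')^2$.

Rescale by $r(t_j')$ near a point where $u(\cdot,t_j')$ is almost maximal. In the limit we obtain a bounded positive entire solution $v$. By \eqref{entropy}, its energies are at most $\frac1{24}<E_U$. So $v$ is in case $(i)$ of Proposition \ref{dichotomy}. For the center $(0,|t|)$, its profile at time $t$ then satisfies $\liminf_{t\to-\infty}\av w\ge2^{1/4}\kappa$. This contradicts \eqref{kaplan}, since $v$ is entire.

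\smallskip\noindent\emph{Step 2: $\Delta u\ge0$.}
For $\ve\in(0,1)$, the function $F=u_t-(1-\ve)u^5=\Delta u+\ve u^5$ satisfies
$$F_t-\Delta F-5u^4F=20(1-\ve)u^3|\nabla u|^2\ge0.$$
Let $f$ be the negative part of $\tau^{5/4}F=\Delta w+\ve w^5$. By Step 1, $w$ and $f$ are bounded for $s\le0$, and
$$\tfrac12\av{f^2}'\le-\av{|\nabla f|^2}+C\av{f^2}.$$
Given $R$, we have $f=0$ in $B_R$ for very negative $s$, because $w\to\kappa$ in $C^2_{loc}$. For large $R$, \eqref{gauss} then gives $\av{f^2}'\le-\av{f^2}$. Since $f$ is bounded, $f=0$ for very negative $s$. By the maximum principle, $F\ge0$ for all $t\le0$. Let $\ve\to0$.

\smallskip\noindent\emph{Step 3.}
Nonnegative superharmonic functions in $\R^3$ satisfy the weak Harnack inequality \cite[Theorem 8.18]{GT}:
\begin{equation}\label{wh}
R^{-3}\int_{B_R}\varphi^2\le C\big(\inf_{B_R}\varphi\big)^2\qquad\hbox{for all }R>0.
\end{equation}
Let $\bar u(t)=\sup u(\cdot,t)$. By \eqref{wh}, the averages of $\bar u-u$ over $B_R$ tend to zero as $R\to\infty$. Averaging the equation, we get $\bar u'=\bar u^5$. So $\bar u=\kappa(T-t)^{-1/4}$ for some $T>0$.

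Suppose $u\not\equiv\bar u$. By the strong minimum principle and forward uniqueness, $u<\bar u$ for very negative $t$. For the center $(a,T)$, put $\varphi_a=\kappa-w>0$ and $q_a(s)=\av{\varphi_a}$. The equation for $w$ and \eqref{wh} give
$$0\le q_a-q_a'\le C\av{\varphi_a^2}\le Cq_a^2,\qquad\hbox{that is,}\qquad 0\le(e^s/q_a)'\le Ce^s.$$
So $e^s/q_a$ has a finite limit $l_a\ge0$ as $s\to-\infty$, and $e^s/q_a\le l_a+Ce^s$.

When $|a|\le\sqrt\tau$, \eqref{wh} gives $q_0\le C\inf_{B_2}\varphi_0\le Cq_a$. Hence $l_a\le Cl_0$ for all $a$. Thus, for fixed $s$, $q_a(s)$ is bounded below by a positive number independent of $a$. But $q_a\le\varphi_a(0,s)$ by superharmonicity, and $\inf_a\varphi_a(0,s)=0$. This is a contradiction.
\end{proof}

We now assume that case $(ii)$ holds, and let $(\mu(t),\xi(t))$ be the branch found there.

\begin{lemma}\label{outer}
For each $\ve>0$ there is $K$ such that, for very negative $t$,
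$$u(x,t)^4\le\ve\,|x-\xi(t)|^{-2}\qquad\hbox{whenever }|x-\xi(t)|\ge K\mu(t).$$
\end{lemma}

\begin{proof}
Otherwise there are $t_j\to-\infty$, numbers $d_j$ with $d_j/\mu(t_j)\to\infty$, and points $|x_j|=1$ such that
$$v_j(x,t)=d_j^{1/2}u\big(\xi(t_j)+d_jx,\,t_j+d_j^2t\big)$$
satisfies $v_j(x_j,0)\ge\beta$ for a fixed $\beta\in(0,1)$.

Use the center $(\xi(t_j),t_j)$, and average the second identity in \eqref{GK} over the $s$-interval given by $K\le\tau/\mu(t_j)^2\le K^2$. By \eqref{toU} and \eqref{kaplan}, the energy at $\tau=K^2\mu(t_j)^2$ is at least $E_U-o(1)$ as $j\to\infty$ and then $K\to\infty$. By \eqref{entropy}, the energy is therefore $E_U-o(1)$ on the whole range $\tau\ge d_j\mu(t_j)$. So Lemma \ref{limits} applies at the scale $d_j$, and $c=0$ because $E_U>\frac1{24}$. This means that
\begin{equation}\label{vanish}
|x|^2|\nabla v_j|^2+v_j^2\to0\quad\hbox{in }L^1_{loc}(\R^3\times(-\infty,0)).
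\end{equation}

Let $\theta>0$ be small. By \eqref{entropy} and the remark at the end of \S\ref{sec3},
$$
\frac1\theta\int_{-2\theta}^{-\theta}\int_{B_{\sqrt\theta}(a)}\big(|\nabla v_j|^2+\theta^{-1}v_j^2\big)\le C\qquad\hbox{for all }a\in\R^3 .
$$
Consider centers $(a,T)$ for $v_j$ with $\frac12\le|a|\le2$ and $-\theta/2\le T\le0$, and average \eqref{E} over $-2\theta\le t\le-\theta$. Use \eqref{vanish} in $B_{1/4}(a)$, and the last bound outside that ball. The average is at most $Ce^{-c/\theta}+o(1)$. By monotonicity and \eqref{kaplan}, uniformly over these centers,
\begin{equation}\label{morrey}
\av{w^2}^3\le Ce^{-c/\theta}+o(1)\qquad\hbox{for }-\theta\le t<T .
\end{equation}

Apply Lemma \ref{doubling} at $(x_j,0)$, with the parameter $L$ replaced by $\sqrt\theta\beta^2/4$. We get a point $(x,t)\in Q_{\sqrt\theta/2}(x_j,0)$ and a radius $\varrho\le\sqrt\theta/4$ such that
$$\varrho\,v_j(x,t)^2=\sqrt\theta\beta^2/4\le1,\qquad v_j\le\sqrt2\,v_j(x,t)\quad\hbox{in }Q_\varrho(x,t).$$
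By interior H\"older estimates, $v_j\ge\frac12v_j(x,t)$ in $Q_{c\varrho}(x,t)$ for a universal $c$. For the center $(x,t)$, at time $t-c^2\varrho^2$, we thus have $\av{w^2}\ge c'\sqrt\theta\beta^2$. This contradicts \eqref{morrey} when $\theta$ is small and $j$ is large.
\end{proof}

Put $\phi(y,t)=\mu^{1/2}u(\xi+\mu y,t)-U(y)$ and $\mathcal E(v)=\int(\frac12|\nabla v|^2-\frac16v^6)$. Note that $\mathcal E(U)=(4\pi)^{3/2}E_U$.

\begin{lemma}\label{energyspace}
For very negative $t$ we have $u(t)\in\dot H^1$ and $\mathcal E(u(t))\le\mathcal E(U)$. Moreover, $\|\nabla\phi(t)\|_2\to0$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Fix $t$. Let $\Gamma=e^{-|x-\xi|^2/4\tau}$ and $P=\int(\frac12|\nabla u|^2+\frac{u^2}{8\tau})\Gamma$, where $\tau>0$ is arbitrary. By \eqref{entropy} with the center $(\xi,t+\tau)$,
\begin{equation}\label{P}
P\le\mathcal E(U)+\frac16\int u^6\Gamma .
\end{equation}
Hardy's inequality gives
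$$\int\frac{u^2\Gamma}{|x-\xi|^2}\le4\int|\nabla(u\sqrt\Gamma)|^2\le4\int\Big(|\nabla u|^2+\frac{3u^2}{4\tau}\Big)\Gamma\le24P.$$
By Lemma \ref{outer} we obtain $(1-4\ve)P\le\mathcal E(U)+\frac16\int_{B_{K\mu}(\xi)}u^6$.

Let $\tau\to\infty$. Then $\nabla u\in L^2$, and $u\in\dot H^1$ because $u$ vanishes at infinity. Now \eqref{P} gives $\mathcal E(u)\le\mathcal E(U)$. Using \eqref{toU} and letting $\ve\to0$, we also get
$$\limsup_{t\to-\infty}\tfrac12\|\nabla u\|_2^2\le\mathcal E(U)+\tfrac16\int U^6=\tfrac12\|\nabla U\|_2^2.$$
With \eqref{toU}, this implies strong convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
By Propositions \ref{dichotomy} and \ref{ode}, only case $(ii)$ remains.

Let $B(\psi)=\int(|\nabla\psi|^2-5U^4\psi^2)$. By (F3), $B$ is nonnegative on $\{\psi\in\dot H^1:\int\psi Y=0\}$, and there it vanishes only on the span of the $Z_i$. Since $B$ is a compact perturbation of $\|\nabla\psi\|_2^2$, on that subspace we have
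$$B(\psi)+\sum_i\Big(\int\psi\chi Z_i\Big)^2\ge c\|\nabla\psi\|_2^2.$$
Let $a=\int\phi Y$, and apply this to $\psi=\phi-aY$. By the orthogonality conditions in \eqref{bubble},
$$B(\phi)\ge c\|\nabla\phi\|_2^2-Ca^2.$$
On the other hand, Lemma \ref{energyspace} gives
$$0\ge\mathcal E(U+\phi)-\mathcal E(U)=\tfrac12B(\phi)+O(\|\nabla\phi\|_2^3).$$
Hence $\|\nabla\phi\|_2\le C|a|$ for very negative $t$.

Define a new time $\vartheta$ by $d\vartheta=\mu^{-2}dt$. Since $\mu^2=o(|t|)$, we have $\vartheta\to-\infty$ as $t\to-\infty$. The equation becomes
$$
\phi_\vartheta=\LL\phi+\mathcal N(\phi)+\frac{\mu_\vartheta}\mu\Big(\frac12+y\cdot\nabla\Big)(U+\phi)+\frac{\xi_\vartheta}\mu\cdot\nabla(U+\phi).
$$
Testing against $\chi Z_i$ gives $|\mu_\vartheta|+|\xi_\vartheta|\le C\mu|a|$. Testing against $Y$, which is orthogonal to all the $Z_i$, gives $a_\vartheta=\gamma a+O(a^2)$. Since $a\to0$, it follows that $a=O(e^{\gamma\vartheta})$.

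Therefore $\mu$ and $\xi$ converge, at the same rate, to some $\mu_\infty>0$ and $\xi_\infty$. After a translation and a scaling we may assume that $(\mu_\infty,\xi_\infty)=(1,0)$. Then $\vartheta=t+O(1)$ and $\|u(t)-U\|_6=O(e^{\gamma t})$. By \eqref{toU} and Lemma \ref{outer}, $u$ is bounded for very negative $t$. So Lemma \ref{unstable} shows that $u=V_k$ for those times. By forward uniqueness, this holds on the whole interval. Hence $u$ is one of the functions \eqref{list}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} G. Ageno, M. del Pino, \emph{Infinite time blow-up for the three dimensional energy critical heat equation in bounded domains}, arXiv:2301.10442.

\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).

\bibitem{BV} M.-F. Bidaut-V\'eron, \emph{Initial blow-up for the solutions of a semilinear parabolic equation with source term}, in \'Equations aux d\'eriv\'ees partielles et applications, Gauthier-Villars, 1998.

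\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{CMR1} C. Collot, F. Merle, P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).

\bibitem{CMR2} C. Collot, F. Merle, P. Rapha\"el, \emph{Stability of type I blow up for the energy critical heat equation}, C. R. Math. Acad. Sci. Paris 355 (2017).

\bibitem{DMRW} M. del Pino, M. Musso, C. Rom\'an, J. Wei, \emph{Interior bubbling solutions for the critical Lin-Ni-Takagi problem in dimension 3}, J. Anal. Math. 137 (2019).

\bibitem{FY} M. Fila, E. Yanagida, \emph{Homoclinic and heteroclinic orbits for a semilinear parabolic equation}, Tohoku Math. J. 63 (2011).

\bibitem{FM} A. Friedman, B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. 34 (1985).

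\bibitem{GS} B. Gidas, J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{GK1} Y. Giga, R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{GK2} Y. Giga, R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. 36 (1987).

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{KM} K. Kim, F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.

\bibitem{K} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.

\bibitem{LZ} Y. Y. Li, L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. 90 (2003).

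\bibitem{MZ} F. Merle, H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964).

\bibitem{PQ} P. Pol\'a\v cik, P. Quittner, \emph{Entire and ancient solutions of a supercritical semilinear heat equation}, Discrete Contin. Dyn. Syst. 41 (2021).

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: parabolic equations}, Indiana Univ. Math. J. 56 (2007).

\bibitem{Q} P. Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. 170 (2021).

\bibitem{R} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).

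\bibitem{SWZ} L. Sun, J. Wei, Q. Zhang, \emph{Bubble towers in the ancient solution of energy-critical heat equation}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{WW} K. Wang, J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.

\end{thebibliography}

\end{document}
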